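\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fz}{\mathfrak z}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\Orth}{\operatorname{O}}
\newcommand{\II}{\operatorname{II}}
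\newcommand{\im}{\operatorname{Im}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tor}{\operatorname{Tor}}

\begin{document}

\title{Cohen--Macaulay algebras of orthogonal modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eichler asked whether algebras of modular forms are Cohen--Macaulay. We prove that, up to scaling, exactly six rational quadratic spaces of signature $(2,n)$ with $n>10$ admit an arithmetic group with this property. They are spanned by the lattices $2U\oplus E_8(-1)\oplus R(-1)$, where $R$ is $A_1$, $A_2$, $D_4$, $E_6$, $E_7$ or $E_8$. For every arithmetic group of every other space with $n>10$, the algebra of modular forms has depth two. We also show that the Satake--Baily--Borel compactification of an orthogonal modular variety of dimension greater than $18$ is never of Fano type, and hence is never a GIT quotient of a projective space. The bound $18$ for Fano type is sharp.
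\end{abstract}

\maketitle

\section{Introduction}

The modular forms for an arithmetic group $\Gamma$ constitute a finitely generated normal graded algebra $M_*(\Gamma)$, which one would like to understand as well as a ring of polynomial invariants. Invariant theory offers two structure theorems. The Shephard--Todd--Chevalley theorem \cite{ST54, Che55} tells us when the invariants of a finite group form a free algebra. The Hochster--Roberts theorem \cite{HR74} says that the invariants of any reductive group form a Cohen--Macaulay algebra, that is, a free module of finite rank over a free subalgebra. In 1971 Eichler \cite{Eic71} raised the question whether algebras of modular forms have the second property. Freitag \cite{Fre72} gave a negative answer for Hilbert modular forms in dimension at least $3$, and Tsuyumine \cite{Tsu86, Tsu88} obtained further negative results, notably for Siegel modular forms.

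In this paper we study Eichler's question on symmetric domains of type IV. By an arithmetic group we always mean a finite index subgroup of $\Orth^+(M)$, where $M$ is an even lattice of signature $(2,n)$, and we call it an arithmetic group of the space $M\otimes\QQ$. Here freeness has received much attention. Shvartsman and Vinberg \cite{SV17} proved that it forces $n\leq 10$. Wang \cite{Wan21} showed that exactly $26$ groups have a free algebra among those containing the discriminant kernel of a lattice $2U\oplus L(-1)$; see also \cite{WW20}. For $n>10$ only isolated examples are understood. Odaka--Oshima \cite{OO21} and Nagano--Ueda \cite{NU22} identified the modular forms for the even unimodular lattice $\II_{2,18}$ with the joint invariants of two binary forms. Two modular varieties of dimension $14$ were identified with GIT quotients in \cite{Laz09, LPZ18}.

Our main result decides, in the whole range where no algebra is free, which quadratic spaces give Cohen--Macaulay algebras. For a root lattice $R$ we put
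$$
M_R=2U\oplus E_8(-1)\oplus R(-1).
$$

\begin{theorem}[Theorem \ref{th:classification} and Theorem \ref{th:CM}]\label{mth1}
Let $V$ be a rational quadratic space of signature $(2,n)$ with $n\geq 11$. The following are equivalent.
\begin{enumerate}
\item $M_*(\Gamma)$ is Cohen--Macaulay for some arithmetic group $\Gamma$ of $V$.
\item $M_*(\Gamma)$ has depth at least $3$ for some arithmetic group $\Gamma$ of $V$.
\item Up to scaling, $V\cong M_R\otimes\QQ$ with $R=A_1$, $A_2$, $D_4$, $E_6$, $E_7$ or $E_8$.
\end{enumerate}
For each of these six lattices the algebra $M_*(\Orth^+(M_R))$ is Cohen--Macaulay. Thus the dimensions $n>10$ in which Cohen--Macaulay algebras occur are exactly $11$, $12$, $14$, $16$, $17$ and $18$.
\end{theorem}

A normal graded algebra of dimension at least $2$ has depth at least $2$. So outside the six spaces the depth is as small as possible, although the Krull dimension is $n+1$. The proof also has the following geometric consequence.

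\begin{corollary}[Corollary \ref{cor:Fano}]\label{mcor}
Let $n\geq 11$. Suppose that the Satake--Baily--Borel compactification attached to $\Gamma$ is of Fano type, for instance a GIT quotient of a product of projective spaces. Then $\Gamma$ belongs to one of the six spaces above. In particular $n\leq 18$.
\end{corollary}

The lattice $\II_{2,18}$ attains the bound. The corollary rules out such a model for the Satake--Baily--Borel compactification of the moduli space of polarized K3 surfaces ($n=19$), whatever the degree and the level, and likewise for cubic fourfolds ($n=20$).

The classification rests on a necessary condition which holds in every dimension.

\begin{theorem}[Theorem \ref{th:necessary}]\label{mth2}
Let $L$ be an even positive definite lattice of rank $r\geq 1$ and let $\Gamma$ have finite index in $\Orth^+(2U\oplus L(-1))$. If $M_*(\Gamma)$ has depth at least $3$, then every cusp form of weight $r/2$ for the Weil representation of $L$ has vanishing zeroth component. In particular, all lattices in the genus of $L$ have the same theta series.
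\end{theorem}

For $\II_{2,18}$ the conclusion is the coincidence of the theta series of $2E_8$ and $D_{16}^+$, which underlies Milnor's isospectral tori \cite{Mil64}. For K3 surfaces of degree two it fails, since the relevant genus contains lattices with root systems $2E_8\oplus A_1$ and $A_{17}$.

The idea is to give a meaning to the divergent series $\sum (v,\cZ)^{-2}$, taken over the vectors $v\in M$ of a fixed negative norm. Convergent series of this shape, with large exponent, were used by Looijenga \cite{Loo03}. Our series has a rational, trigonometric or elliptic substitute near each point of the compactification, and the depth assumption lets us glue these to a meromorphic modular form of weight $2$. Its first Fourier--Jacobi coefficient obstructs cusp forms by the residue argument of \cite{Bor99}. This reverses Borcherds' singular additive lift \cite[Theorem 14.3]{Bor98}; for Fourier--Jacobi expansions of meromorphic forms see \cite{WW24}. In the classification we reduce to anisotropic discriminant forms, as Bruinier, Ehlen and Freitag \cite{BEF16} did in weight $1+n/2$. We also combine signs of Eisenstein coefficients with a differential operator, two tools familiar from the theory of reflective forms \cite{Sch06, Wan21b}. For the converse we apply Kempf's collapsing technique \cite{Kem76} to families of singular Weierstrass surfaces.

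\begin{remark}
The six root systems are the simply laced members of Deligne's exceptional series \cite{Del96}. For $R=E_8$ the Cohen--Macaulay property follows from \cite{OO21, NU22, HR74}, and we build on that case. We prove more precisely that every group with $n\geq 11$ and depth at least $3$ lies in one of twelve explicit groups. We do not determine which subgroups of these have Cohen--Macaulay algebras.
\end{remark}

Section \ref{sec:prelim} collects the background. Theorem \ref{mth2} is proved in \S\ref{sec:necessary}. In \S\ref{sec:classification} we deduce the classification and Corollary \ref{mcor}. In \S\ref{sec:sufficient} we describe the six algebras explicitly and show that they are Cohen--Macaulay.

\section{Modular forms and discriminant forms}\label{sec:prelim}

\subsection{Orthogonal modular forms}\label{sec:omf}
Let $M$ be an even lattice of signature $(2,n)$ with $n\geq 3$. Let $\cL(M)$ be a connected component of
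$$
\{\cZ\in M\otimes\CC : (\cZ,\cZ)=0,\ (\cZ,\bar\cZ)>0\},
$$
let $\cD$ be its projectivization, and let $\Orth^+(M)$ be the group of isometries of $M$ preserving it. A modular form of weight $k$ for a finite index subgroup $\Gamma$ is a $\Gamma$-invariant holomorphic function on $\cL(M)$ which is homogeneous of degree $-k$. Multiplying the bilinear form by a positive number does not affect this notion.

By \cite{BB66}, $X_\Gamma=\Proj M_*(\Gamma)$ is a normal compactification of $\cD/\Gamma$ whose boundary has dimension at most $1$. The sheaf $\cO(2)$ on $X_\Gamma$ is reflexive. Its analytic sections over an open set are the $\Gamma$-invariant holomorphic functions of degree $-2$ on the preimage of that set in $\cL(M)$. If $\fm$ is the irrelevant ideal, then
\begin{equation}\label{eq:depth}
H^1(X_\Gamma,\cO(2))\cong H^2_\fm(M_*(\Gamma))_2 .
\end{equation}
This space therefore vanishes when $M_*(\Gamma)$ has depth at least $3$ at $\fm$.

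We need the local structure of $X_\Gamma$ (see \cite{BB66, Loo03}). Each point $x$ has arbitrarily small neighbourhoods meeting $\cD/\Gamma$ in a set $N/\Gamma_x$, where $N\subset\cD$ is open and $\Gamma_x$ is the stabilizer of a representative of $x$. A boundary point is attached to a primitive isotropic sublattice $I\subset M$ of rank $1$ or $2$, which $\Gamma_x$ preserves. For each non-zero $c\in I$, the function
$$
h_c(\cZ)=(\cZ,\bar\cZ)/|(\cZ,c)|^2
$$
exceeds any given bound on $N$ once the neighbourhood is small enough.

\subsection{Modular forms for the Weil representation}
The discriminant form of an even lattice $L$ is the group $[L]=L^\vee/L$ with the quadratic form $Q(\gamma)=(\gamma,\gamma)/2 \bmod 1$. It determines the signature of $L$ modulo $8$. A \emph{value} of a discriminant form $\fD$ is a number in the open interval $(0,1)$ congruent to some $Q(\gamma)$. We use two results of Nikulin \cite[Corollaries 1.10.2 and 1.13.5]{Nik80}. Suppose that $\fD$ is generated by $l$ elements. Then it is realized by an even lattice of any signature $(t_+,t_-)$ with $t_++t_->l$ and with $t_+-t_-$ in the correct class modulo $8$. Moreover, an indefinite even lattice of rank at least $l+3$ with discriminant form $\fD$ splits off a hyperbolic plane $U$.

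We write $S_k(\fD)$ for the space of cusp forms $g=(g_\gamma)_{\gamma\in\fD}$ of weight $k$ for the Weil representation of $\Mp_2(\ZZ)$ on $\CC[\fD]$. This representation is unitary. We normalize it so that, for positive definite $L$ of rank $r$, the functions
$$
\theta_\gamma(\tau,\fz)=\sum_{\ell\in\gamma}q^{(\ell,\ell)/2}\zeta^\ell,\qquad q=e^{2\pi i\tau},\quad \zeta^\ell=e^{2\pi i(\ell,\fz)},
$$
give a modular form $\Theta_L=(\theta_\gamma(\tau,0))_\gamma$ of weight $r/2$ for $[L]$.

Let $\Lambda$ be an even lattice of rank $2k\geq 5$ with $2j$ negative squares, and let $\fD=[\Lambda]$. Let $\mathcal E_k$ be the Eisenstein series of weight $k$ with constant term the basis vector $\mathbf e_0$. It depends only on $\fD$ and $k$, and it takes values in the subrepresentation generated by $\mathbf e_0$. By \cite{BK01}, for $m>0$ with $m\equiv Q(\gamma)$ the coefficient of $q^m\mathbf e_\gamma$ is
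\begin{equation}\label{eq:Eis}
e_k(\gamma,m)=(-1)^j\frac{(2\pi)^k m^{k-1}}{\Gamma(k)\sqrt{|\fD|}}\prod_p\delta_p(\gamma,m).
\end{equation}
Here $\delta_p(\gamma,m)\geq 0$ is the $p$-adic density of vectors of norm $2m$ in the coset $\gamma$, and the product converges absolutely.

\section{A necessary condition to be Cohen--Macaulay}\label{sec:necessary}

Fix a positive integer $m$ and put $\Omega=\{v\in M:(v,v)=-2m\}$. The hyperplanes $v^\perp$ with $v\in\Omega$ form a locally finite family in $\cD$.

\begin{lemma}\label{lem:height}
Let $c\in M$ be isotropic and let $v\in\Omega$ satisfy $(v,c)\neq 0$. Then $h_c\leq 4m$ on $v^\perp\cap\cD$.
\end{lemma}

\begin{proof}
Let $(v,\cZ)=0$ and let $\Pi$ be the positive plane spanned by the real and imaginary parts of $\cZ$. The projection of $c$ to $\Pi$ has norm $2/h_c(\cZ)$, so its projection to $\Pi^\perp$ has norm $-2/h_c(\cZ)$. The space $\Pi^\perp$ is negative definite and contains $v$. The Cauchy--Schwarz inequality gives $1\leq (v,c)^2\leq 4m/h_c(\cZ)$.
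\end{proof}

\begin{proposition}\label{prop:Cousin}
Assume that $H^1(X_\Gamma,\cO(2))=0$ for some finite index subgroup $\Gamma<\Orth^+(M)$. Then there is an $\Orth^+(M)$-invariant meromorphic function $F$ on $\cL(M)$, homogeneous of degree $-2$, such that for every $\cZ_0\in\cL(M)$ the difference
\begin{equation}\label{eq:polar}
F(\cZ)-\sum_{v\in\Omega,\ (v,\cZ_0)=0}(v,\cZ)^{-2}
\end{equation}
is holomorphic near $\cZ_0$.
\end{proposition}

\begin{proof}
We first find a $\Gamma_x$-invariant solution near each $x\in X_\Gamma$. At an interior point we take the finite sum in \eqref{eq:polar}. Let $x$ be a boundary point attached to $I$. The set $\Omega\cap I^\perp$ is stable under translation by $I$, and we put $\Omega_I=(\Omega\cap I^\perp)/I$.

If $I$ has rank $2$, then $\Omega_I$ is finite because $I^\perp/I$ is definite, and $(I,\cZ)$ is a lattice in $\CC$. Using the Weierstrass function of this lattice, we set
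$$
F_I(\cZ)=\sum_{v\in\Omega_I}\wp\bigl((v,\cZ);(I,\cZ)\bigr).
$$
If $I=\ZZ c$, we set
\begin{equation}\label{eq:trig}
F_I(\cZ)=\frac{1}{(c,\cZ)^2}\sum_{v\in\Omega_I}\frac{\pi^2}{\sin^2\bigl(\pi(v,\cZ)/(c,\cZ)\bigr)}.
\end{equation}
The imaginary part of $(v,\cZ)/(c,\cZ)$ equals $(v,Y)$ for a vector $Y$ of positive norm in the Lorentzian space spanned by $I^\perp/I$. The number of $v\in\Omega_I$ with $|(v,Y)|\leq t$ grows polynomially in $t$, whereas the terms decay exponentially in $|(v,Y)|$. Hence the series converges locally uniformly as a series of meromorphic functions.

In both cases $F_I$ has degree $-2$, is invariant under the stabilizer of $I$, and has exactly the polar parts prescribed by the vectors in $\Omega\cap I^\perp$. Apply Lemma \ref{lem:height} to the members of a basis of $I$. By \S\ref{sec:omf}, the hyperplanes of the remaining vectors of $\Omega$ avoid a small neighbourhood of $x$. Thus $F_I$ is a solution near $x$.

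The differences of these local solutions form a \v Cech $1$-cocycle with values in $\cO(2)$. By GAGA and the assumption, it is a coboundary. We obtain a global $\Gamma$-invariant solution, and we take its average over the cosets of $\Gamma$ in $\Orth^+(M)$.
\end{proof}

\begin{theorem}\label{th:necessary}
Let $M=2U\oplus L(-1)$ with $\rank(L)=r\geq 1$, and let $\Gamma<\Orth^+(M)$ have finite index. Assume that $H^1(X_\Gamma,\cO(2))=0$. Then $g_0=0$ for every $g\in S_{r/2}([L])$. In particular, all lattices in the genus of $L$ have the same theta series.
\end{theorem}

\begin{proof}
Let $F$ be given by Proposition \ref{prop:Cousin}. Write $M=U\oplus K$ with $K=U\oplus L(-1)$, and let $c$ be an isotropic basis vector of the first summand. The normalization $(\cZ,c)=1$ identifies $\cD$ with a tube domain in $K\otimes\CC$. We write its points as $Z=(\tau,\fz,\omega)$ and put $Y=\im Z$, so that $h_c=2(Y,Y)$. We write vectors of $K^\vee$ as $\lambda=(a,\ell,b)$ with $a,b\in\ZZ$ and $\ell\in L^\vee$, in such a way that
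$$
(\lambda,Z)=a\tau+(\ell,\fz)+b\omega,\qquad (\lambda,\lambda)=2ab-(\ell,\ell).
$$

Let $F_c$ be the function \eqref{eq:trig}. By Lemma \ref{lem:height}, $F-F_c$ is holomorphic on the convex tube $(Y,Y)>2m$. It is invariant under translations by $K$ and under the isometries of $K$ preserving the positive cone. It therefore has a Fourier expansion indexed by $K^\vee$ whose coefficients are invariant under these isometries. Koecher's argument shows that the coefficient of any $\lambda$ of negative norm vanishes. Indeed, there is an isotropic $e\in K$ in the closure of the positive cone with $(\lambda,e)<0$. The powers of a non-trivial Eichler transvection along $e$ carry $\lambda$ to vectors $\lambda_j$ with $(\lambda_j,Y)\to-\infty$, so a non-zero coefficient would contradict convergence.

The function $F_c$ is the sum of $\pi^2/\sin^2(\pi(\lambda,Z))$ over all $\lambda\in K$ of norm $-2m$. Fix $(\tau,\fz)$. If $\im\omega$ is large, then $(\lambda,Y)>0$ for all such $\lambda$ with $b>0$. We expand the terms belonging to $\pm\lambda$ by
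$$
\frac{\pi^2}{\sin^2\pi w}=-4\pi^2\sum_{j\geq 1}je^{2\pi i jw},\qquad \im w>0 .
$$
The terms with $b=0$ do not depend on $\omega$. Hence the coefficient of $e^{2\pi i\omega}$ in $F_c$ is
$$
-8\pi^2\sum_{\ell\in L}q^{(\ell,\ell)/2-m}\zeta^\ell=-8\pi^2q^{-m}\theta_0(\tau,\fz).
$$

Let $\phi(\tau,\fz)$ be the coefficient of $e^{2\pi i\omega}$ in $F$, computed for large $\im\omega$. It is holomorphic on $\HH\times(L\otimes\CC)$. Since $F$ is invariant under the Jacobi group, $\phi$ transforms as a Jacobi form of weight $2$ and index $1$ for $L$. Consider its theta decomposition $\phi=\sum_\gamma f_\gamma(\tau)\theta_\gamma(\tau,\fz)$. The two preceding paragraphs show that the only term with negative exponent in $(f_\gamma)_\gamma$ is the term $-8\pi^2q^{-m}$ of $f_0$.

Now let $g\in S_{r/2}([L])$. As $g$ transforms like $\Theta_L$, the function $\sum_\gamma f_\gamma g_\gamma$ is a weakly holomorphic modular form of weight $2$ for $\SL_2(\ZZ)$. Its constant term vanishes by the residue theorem. Since $g$ is a cusp form, this constant term is $-8\pi^2$ times the coefficient of $q^m$ in $g_0$. The integer $m\geq 1$ was arbitrary, so $g_0=0$.

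If $L'$ lies in the genus of $L$, we identify $[L']$ with $[L]$ and apply this to the cusp form $\Theta_L-\Theta_{L'}$.
\end{proof}

\section{Classification of Cohen--Macaulay algebras}\label{sec:classification}

We first show that for $n\geq 11$ the two hyperbolic planes in Theorem \ref{th:necessary} are always available. The argument uses the classical transformations of Watson \cite{Wat62}.

\begin{lemma}\label{lem:reduction}
Let $\Gamma$ be an arithmetic group of a space $V$ of signature $(2,n)$ with $n\geq 11$. After rescaling $V$, the group $\Gamma$ preserves an even lattice $M=2U\oplus L(-1)$ with the following properties. For odd $p$, the $p$-part of $[L]$ is $(\ZZ/p)^a$ with $a\leq n/2+1$. The $2$-part is the product of $(\ZZ/2)^a$, $a\leq n/2+1$, with a group of order $1$ or $4$.
\end{lemma}

\begin{proof}
Start with a $\Gamma$-stable integral lattice $N$. If $N^\vee/N$ has an element of order $p^2$, then $N+(p^{-1}N\cap pN^\vee)$ is a strictly larger $\Gamma$-stable integral lattice. So we may assume that for each $p$ we have $N\otimes\ZZ_p=N_0\oplus N_1(p)$ with $N_0$ and $N_1$ unimodular. Replacing $N$ by $(N^\vee\cap p^{-1}N)(p)$ interchanges $N_0$ and $N_1$, and does not change the ranks of the Jordan components at other primes. Thus we may also assume $\rank(N_1)\leq n/2+1$ for every $p$.

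Let $M$ be the even sublattice of $N$. It differs from $N$ only in the component $N_0$ at $2$, so its discriminant group has the stated form. This group is generated by $\lfloor n/2\rfloor+3\leq n-3$ elements. By Nikulin's result, applied twice, $M$ splits off $2U$.
\end{proof}

\begin{definition}
Let $\fD$ be a discriminant form of signature $r\bmod 8$. The pair $(\fD,r)$ is \emph{obstructed} if some $g\in S_{r/2}(\fD)$ has $g_0\neq 0$.
\end{definition}

In what follows a root is a vector of norm $2$.

\begin{lemma}\label{lem:tests}
Let $r\geq 9$. Each of the following conditions implies that $(\fD,r)$ is obstructed.
\begin{enumerate}
\item The pair $(H^\perp/H,r)$ is obstructed for some isotropic subgroup $H<\fD$.
\item Two even positive definite lattices of rank $r$ with discriminant form $\fD$ have different numbers of roots.
\item The group $\fD$ is generated by at most $4$ elements and has a value $m\leq (r-4)/24$.
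\end{enumerate}
\end{lemma}

\begin{proof}
(1) A cusp form $g$ for $H^\perp/H$ lifts to a cusp form for $\fD$ whose $\gamma$-component is $g_{\gamma+H}$ for $\gamma\in H^\perp$ and is zero otherwise (see \cite[Chapter 5]{Bru02}). The zeroth component is unchanged.

(2) Take the difference of the two theta series.

(3) Put $k=r/2$ and $\mu=(k-2)/12=(r-4)/24$, and let $Q(\gamma)\equiv m$. The form $\fD$ is realized by even lattices of signatures $(r,0)$ and $(r-6,2)$. Formula \eqref{eq:Eis} for the second lattice gives $e_{k-2}(\gamma,m)\leq 0$. Over each $\ZZ_p$ the first lattice has a unimodular summand of rank at least $5$, and hence splits off a hyperbolic plane. All its local densities are therefore positive, and $e_k(\gamma,m)>0$.

Let $G_2=1-24\sum_{j\geq1}\sigma_1(j)q^j$. Using the Serre derivative we form the modular form of weight $k$
$$
g=\Bigl(q\frac{d}{dq}-\mu G_2\Bigr)\mathcal E_{k-2}+\mu\,\mathcal E_k .
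$$
Its constant term is zero, so it is a cusp form. Since $0<m<1$, its coefficient at $q^m\mathbf e_\gamma$ is
$$
(m-\mu)\,e_{k-2}(\gamma,m)+\mu\,e_k(\gamma,m)>0 .
$$
Thus $g\neq 0$. If $g_0$ were zero, then by modularity every $g(\tau)$ would be orthogonal to the subrepresentation generated by $\mathbf e_0$. But $g$ takes its values in that subrepresentation. Hence $g_0\neq 0$.
\end{proof}

\begin{proposition}\label{prop:anisotropic}
Let $r\geq 9$ and let $\fD$ be anisotropic. If $(\fD,r)$ is not obstructed, then $\fD=[R]$ and $r=8+\rank(R)$, where $R$ is $A_1$, $A_2$, $D_4$, $E_6$, $E_7$ or $E_8$.
\end{proposition}

\begin{proof}
We use the well-known list of anisotropic forms (see e.g. \cite{BEF16}). For odd $p$, a non-trivial $p$-part either has order $p$, or has order $p^2$ and takes all values $j/p$. Its signature is even. The possible $3$-parts are $0$, $[A_2]$, $[E_6]$ and $[2A_2]$, where $[A_2]$ has the value $1/3$ and $[E_6]$ has the value $2/3$. The sixteen possible $2$-parts are
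$$
0,\qquad [A_1],\qquad [E_7],\qquad [D_j]\quad(1\leq j\leq 7),\qquad [A_1\oplus D_j]\quad(1\leq j\leq 7,\ j\neq 6).
$$
Here $D_j$ is the even sublattice of $\ZZ^j$. The form $[A_1]$ has the value $1/4$, the form $[E_7]$ has the value $3/4$, and $[D_j]$ has the values $1/2$ and $j/8$. In particular $\fD$ is generated by $3$ elements, and Lemma \ref{lem:tests} (3) shows that
\begin{equation}\label{eq:values}
\text{every value of $\fD$ is greater than } (r-4)/24\geq 5/24 .
\end{equation}
A value at most $1/4$, $1/3$ or $1/2$ therefore implies $r=9$, $r\leq 11$ or $r\leq 15$, respectively. Values of different $p$-parts may be added modulo $1$. We call a sum \emph{forbidden} if its fractional part lies in $(0,5/24]$.

\emph{Step 1: a prime $p\geq 5$ divides $|\fD|$.} As $1/p$ is not a value, the $p$-part has order $p$, and its values are the $j/p$ with $j$ a quadratic non-residue. The least non-residue is smaller than $1+\sqrt p$ and must exceed $5p/24$. Hence $p\leq 31$, and inspection leaves $p=5,7,23$.
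\begin{itemize}
\item[(a)] Let $p=23$. The value $5/23$ gives $r=9$, so the $2$-part is non-trivial. But the sums $\frac{19}{23}+\frac14$, $\frac{14}{23}+\frac12$ and $\frac{7}{23}+\frac34$ are all forbidden.
\item[(b)] Let $p=7$, so that the $7$-part is $[A_6]$. The sums $\frac67+\frac14$, $\frac37+\frac34$, $\frac57+\frac13$, $\frac37+\frac23$ and $\frac37+\frac35$ are forbidden. Hence $\fD$ is $[A_6]$ or $[A_6\oplus D_j]$. In the second case $\frac57+\frac12\equiv\frac3{14}$ gives $r=9$ and $j=3$, and then $\frac57+\frac38$ is forbidden. This leaves $([A_6],14)$.
\item[(c)] Let $p=5$, so that the $5$-part is $[A_4]$. The sums $\frac25+\frac34$, $\frac35+\frac12$ and $\frac25+\frac23$ are forbidden. The rest of $\fD$ is thus $0$, $[A_1]$, $[A_2]$ or $[A_1\oplus A_2]$. The signature gives $r\geq 12$, which excludes the values $1/4$ and $1/3$. This leaves $([A_4],12)$.
\end{itemize}

\emph{Step 2: no prime $p\geq 5$ divides $|\fD|$.} We use \eqref{eq:values} and the signature in each case.
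\begin{itemize}
\item[(d)] If the $2$-part is trivial, we get $([A_2],10)$, $([E_6],14)$, or $(0,r)$ with $8\mid r$.
\item[(e)] If the $2$-part is $[A_1]$, then $r=9$ and we get $([A_1],9)$.
\item[(f)] If the $2$-part is $[E_7]$, then the forbidden sum $\frac34+\frac13$ leaves $([E_7],15)$ and $([E_7\oplus E_6],13)$.
\item[(g)] Otherwise $1/2$ is a value, so $r\leq 15$. As $\frac12+\frac23$ is forbidden, the $3$-part is $0$ or $[A_2]$. The $2$-part $[A_1\oplus D_j]$ would give $r=9$ and hence $j\equiv 0$ or $6 \bmod 8$, which is impossible. The form $[D_j\oplus A_2]$ would give $r\leq 11$ and hence $j=1$ or $7$, but then $\frac18$ or $\frac78+\frac13\equiv\frac5{24}$ is a value. This leaves $([D_j],j+8)$.
\end{itemize}

\emph{Step 3.} We remove the unwanted pairs by Lemma \ref{lem:tests} (2).
\begin{itemize}
\item For $(0,r)$ with $r\geq 24$, take a sum of copies of $E_8$ and replace three of them by the Leech lattice.
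\item For $([D_j],j+8)$, the numbers of roots of $D_{j+8}$ and $E_8\oplus D_j$ differ by $32(j-4)$. Thus $j=4$.
\item For $([A_4],12)$, the orthogonal complements of $A_4$ in $2E_8$ and in $D_{16}^+$ have $260$ and $220$ roots.
\item For $([E_7\oplus E_6],13)$, the lattices $E_8\oplus A_5$ and $E_7\oplus E_6$ are both complements of $A_1\oplus A_2$ in $2E_8$. They have $270$ and $198$ roots.
\item For $([A_6],14)$, the lattice $E_8\oplus A_6$ has $282$ roots and is a complement of $\left(\begin{smallmatrix}2&1\\1&4\end{smallmatrix}\right)$ in $2E_8$. Another copy of this binary lattice is spanned by $\alpha$ and $\beta+\beta'$, where $\alpha,\beta$ are roots of the first $E_8$ with $(\alpha,\beta)=1$ and $\beta'$ is a root of the second. Its complement has root system $E_6\oplus E_7$, hence $198$ roots.
\end{itemize}
Only the six pairs in the statement remain.
\end{proof}

\begin{theorem}\label{th:classification}
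Let $\Gamma$ be an arithmetic group of a space $V$ of signature $(2,n)$ with $n\geq 11$. Assume that $H^1(X_\Gamma,\cO(2))=0$, as is the case when $M_*(\Gamma)$ has depth at least $3$. Then, up to scaling, $V=M_R\otimes\QQ$ with $R=A_1$, $A_2$, $D_4$, $E_6$, $E_7$ or $E_8$. Moreover $\Gamma<\Orth^+(M)$, where $M$ is one of the six lattices $M_R$ or one of the six lattices
\begin{equation}\label{eq:extra}
U\oplus U(p)\oplus (E_8\oplus R)(-1),\qquad 2U(p)\oplus (E_8\oplus R)(-1),\qquad 2U(p)\oplus (E\oplus R)(-1),
\end{equation}
with $(p,R,E)=(2,D_4,D_8)$ or $(3,A_2,E_6\oplus A_2)$.
\end{theorem}

\begin{proof}
Choose $M=2U\oplus L(-1)$ as in Lemma \ref{lem:reduction}, and put $r=n-2$ and $\fD=[L]$. By Theorem \ref{th:necessary}, the pair $(\fD,r)$ is not obstructed. Let $L_0$ be a maximal even overlattice of $L$. Then $[L_0]$ is anisotropic, and $([L_0],r)$ is not obstructed by Lemma \ref{lem:tests} (1). Proposition \ref{prop:anisotropic} shows that $L_0$ lies in the genus of $E_8\oplus R$ for one of the six $R$. This proves the first assertion.

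The minimal number of generators of the $2$-part of $\fD$ has the parity of $r$, as for any even lattice. The $2$-adic valuation of $|\fD|$ has the parity of that of $\det R$, which is again the parity of $r$. So $\fD$ has no factor $\ZZ/4$, and its exponent is squarefree. An isotropic element of order $p$ then lies in an orthogonal summand of order $p^2$, isomorphic to $[U(p)]$ or, if $p=2$, possibly to $[A_1\oplus E_7]$. Thus $\fD$ is the orthogonal sum of $[R]$ and $s$ such summands. For each summand $\mathfrak P$, the pair $([R]\oplus\mathfrak P,r)$ is not obstructed, by Lemma \ref{lem:tests} (1).

Lemma \ref{lem:tests} (3) excludes $\mathfrak P=[U(p)]$ for $p\geq 5$, $\mathfrak P=[U(3)]$ for $r\geq 12$, and $\mathfrak P=[A_1\oplus E_7]$ for $r\geq 10$. It also excludes $\mathfrak P=[U(2)]$ for $r=14,15,16$, through the values $\frac16$, $\frac14$, $\frac12$. For $r=9$ both $2$-adic summands give the common discriminant form of $D_8\oplus A_1$ and $E_7\oplus 2A_1$, and these lattices have $114$ and $130$ roots.

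Next let $(R,p)=(A_1,3)$ or $(A_2,2)$. For $v\in E_8\oplus R$ of norm $2p$, the sublattice $\{x:(x,v)\equiv 0\bmod p\}$ has discriminant form $[R]\oplus[U(p)]$. If $v\in E_8$, it has $80$ roots in the first case and $118$ in the second. If the $R$-component of $v$ is a root, the numbers are $84$ and $130$. These cases are therefore excluded too.

Hence either $s=0$, or $\fD=[R]\oplus s[U(p)]$ with $(R,p)=(A_2,3)$ or $(D_4,2)$. Lemma \ref{lem:reduction} gives $s\leq 3$ for $p=3$ and $s\leq 4$ for $p=2$. If $s=4$, we replace $M$ by $M^\vee(2)$, which has $s=2$. These lattices are determined by their signatures and discriminant forms \cite[Corollary 1.13.3]{Nik80}, and we obtain the stated list.
\end{proof}

Recall that a normal projective variety $X$ is of \emph{Fano type} if $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is ample for some effective $\QQ$-divisor $\Delta$. By \cite{BGLM24}, a projective GIT quotient of such a variety by a reductive group is again of Fano type.

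\begin{corollary}\label{cor:Fano}
If $n\geq 11$ and $X_\Gamma$ is of Fano type, then the conclusions of Theorem \ref{th:classification} hold.
\end{corollary}

\begin{proof}
An element of $\Gamma$ fixing a divisor of $\cD$ pointwise has an eigenspace of dimension at least $n+1$ containing that divisor. The eigenvalue is then real, hence equal to $\pm1$, and the element acts trivially in weight $2$. So the reflexive powers of $\cO(2)$ are the sheaves $\cO(2j)$, and $\cO(2)$ is the sheaf of an ample $\QQ$-Cartier Weil divisor. The Kawamata--Viehweg vanishing theorem gives $H^1(X_\Gamma,\cO(2))=0$.
\end{proof}

\section{A sufficient condition to be Cohen--Macaulay}\label{sec:sufficient}

It remains to prove that the six algebras $M_*(\Orth^+(M_R))$ are Cohen--Macaulay. We realize them as rings of invariants of a Borel subgroup of $G=\SL_2(\CC)$. Such rings are not covered by the Hochster--Roberts theorem, so we then prove a criterion for them.

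Let $V_j$ be the space of binary forms of degree $j$. We write a point of $V_8\oplus V_{12}$ as a pair of polynomials $a=\sum_{i=0}^8a_it^i$, $b=\sum_{j=0}^{12}b_jt^j$, and attach to it the Weierstrass surface over $\PP^1$
$$
y^2=x^3+a(t)x+b(t).
$$
If this surface has at worst rational double points, then its minimal resolution is a K3 surface and $(a,b)$ is $G$-stable \cite{Mir81}. The period of the $2$-form $dt\wedge dx/y$ lies in $\cL(\II_{2,18})$, where $\II_{2,18}=M_{E_8}$ is the orthogonal complement of the fibre and the section. Let $P=\CC[a_i,b_j]$, graded by $\deg a_i=4$ and $\deg b_j=6$. We quote two results.

\begin{theorem}[{\cite[Theorem 7.9]{OO21}, \cite[\S2]{NU22}}]\label{th:18}
The period map induces an isomorphism of graded algebras $M_*(\Orth^+(\II_{2,18}))\cong P^G$.
\end{theorem}

\begin{theorem}[\cite{VdB91}; see also \cite{Bro94}]\label{th:VdB}
For $0\leq j<60$, the module of covariants $(P\otimes V_j)^G$ is zero or a Cohen--Macaulay $P^G$-module of dimension $19$.
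\end{theorem}

The second statement is Stanley's criterion for $\SL_2$. The bound is $\sigma-2$, where $\sigma=62$ is the sum of the positive weights of $V_8\oplus V_{12}$.

Let $B<G$ be the stabilizer of $t=0$. A rational $B$-module $N$ has a grading by \emph{$B$-weights}, written $N=\bigoplus N_j$, and a locally nilpotent operator $\partial\colon N_j\to N_{j+2}$. Then
\begin{equation}\label{eq:Bcoh}
N^B=\ker(\partial\colon N_0\to N_2),\qquad H^1(B,N)=N_2/\partial N_0 .
\end{equation}
On $P$, the variables $a_i$ and $b_j$ have $B$-weights $8-2i$ and $12-2j$, and $\partial$ is the derivation
$$
\partial a_i=(9-i)a_{i-1},\qquad \partial b_j=(13-j)b_{j-1},\qquad \partial a_0=\partial b_0=0 .
$$

Let $R\neq E_8$ be one of our root lattices. Let $S$ be its orthogonal complement in $E_8$ and put $\rho=\rank(S)$. We define a $P$-algebra $T$ by the following table, in which $u$ is a new variable of degree $2$ and $B$-weight $4$ with $\partial u=0$.
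$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|l}
n&R&S&T\\ \hline
17&E_7&A_1&T'=P[u]/(a_0+3u^2,\ b_0-2u^3,\ b_1+a_1u)\\
16&E_6&A_2&T'/(h),\quad h=a_1^2-12u(a_2u+b_2)\\
14&D_4&D_4&P/(a_0,a_1,\ b_0,b_1,b_2)\\
12&A_2&E_6&P/(a_0,a_1,a_2,\ b_0,\dots,b_3)\\
11&A_1&E_7&P/(a_0,a_1,a_2,\ b_0,\dots,b_4)
\end{array}
$$
The ideals are $B$-stable. For instance, in $T'$ we have $\partial a_1=-24u^2$ and $\partial(a_2u+b_2)=-4a_1u$, so that $\partial h=0$. The ring $T$ is a polynomial ring, except for $S=A_2$, where it is a polynomial ring over a quadric cone. In all cases $T$ is normal, Cohen--Macaulay, finite over $P$ and of dimension $21-\rho$.

\begin{proposition}\label{prop:model}
There is an isomorphism of graded algebras $M_*(\Orth^+(M_R))\cong T^B$.
\end{proposition}

\begin{proof}
We show that both sides are the normalization of the same quotient of $P^G$.

Let $W=\Spec T$. The equations of $T'$ say that the Weierstrass surface is singular at $(t,x,y)=(0,u,0)$, and $h=0$ says that the Hessian degenerates there. The last three rows are the conditions for a fibre of type $\mathrm{I}_0^*$, $\mathrm{IV}^*$, $\mathrm{III}^*$ at $t=0$. The variety $W$ is stable under adding multiples of $t^3$ to $b$. By Bertini's theorem, a general member of $W$ is smooth away from $t=0$. It thus has exactly one singular point, and this point has type $S$.

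Let $Y\subset V_8\oplus V_{12}$ be the image of the proper map from $G\times_BW$. The uniqueness of the singular point shows that $G\times_BW\to Y$ is birational. Hence $\CC[G\times_BW]$ is the normalization of $\CC[Y]$. Its ring of $G$-invariants is $T^B$, which is therefore normal and finite over $\CC[Y]^G$. A general point of $Y$ is stable, so some non-zero element of $\CC[Y]^G$ vanishes on the non-normal locus of $Y$. The two rings agree after inverting this element. Thus $T^B$ is the normalization of $\CC[Y]^G$, and its dimension is $19-\rho$.

On the other hand, $M_R$ is the orthogonal complement of $S(-1)$ in $\II_{2,18}$. Every isometry of $M_R$ extends to $\II_{2,18}$, because $\Orth(S)\to\Orth([S])$ is onto. Restriction of modular forms and Theorem \ref{th:18} thus give a homomorphism $P^G\to M_*(\Orth^+(M_R))$. It is finite, since the map of modular varieties extends to the Satake--Baily--Borel compactifications. Let $Y'\subset\Spec P^G$ be the image of the spectrum. It is irreducible of dimension $19-\rho$. For very general $\cZ\in\cL(M_R)$ we have $\cZ^\perp\cap\II_{2,18}=S(-1)$. An isometry of $\II_{2,18}$ which maps such a $\cZ$ into $\cL(M_R)$ must then preserve $M_R$. So $M_*(\Orth^+(M_R))$ is the normalization of $\CC[Y']$.

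Finally, the exceptional curves of a general member of $Y$ span a copy of $S(-1)$ in $\II_{2,18}$ orthogonal to the period. Every copy is primitive, as $[S]$ is anisotropic. All copies are equivalent under $\Orth(\II_{2,18})$ by \cite[Theorem 1.14.4]{Nik80}, and also under $\Orth^+(\II_{2,18})$, since we may compose with $-1$ on a summand $U$ of $M_R$. Hence $\Spec\CC[Y]^G\subset Y'$, and equality holds by dimension.
\end{proof}

The next proposition is our sufficient condition. The spaces $\Tor_i^P(T,\CC)$ are finite dimensional $B$-modules. They vanish for $i>\rho+1$, because $T$ is a Cohen--Macaulay $P$-module of codimension $\rho+1$.

\begin{proposition}\label{prop:criterion}
The algebra $T^B$ is Cohen--Macaulay provided that
\begin{enumerate}
\item[(a)] all $B$-weights of $\Tor_i^P(T,\CC)$ lie between $0$ and $61$, and are positive for $i=\rho+1$;
\item[(b)] the map $\partial\colon T_0\to T_2$ is surjective.
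\end{enumerate}
\end{proposition}

\begin{proof}
For a $B$-module $N$, let $R\Gamma(N)$ be the derived global sections of the associated sheaf on $G/B=\PP^1$, and let $H^0(N)$, $H^1(N)$ be its cohomology. These are $G$-modules, and $H^q(N)^G=H^q(B,N)$ (see \cite{Jan03}). With our conventions the character of $B$-weight $j$ gives the sheaf $\cO_{\PP^1}(-j)$. For $j=0$ its cohomology is $V_0$ in degree $0$, for $j=1$ it is zero, and for $j\geq 2$ it is $V_{j-2}$ in degree $1$.

The complex $R\Gamma(T)$ of graded $G$-equivariant $P$-modules computes the cohomology of the structure sheaf of $G\times_BW$. This cohomology is finitely generated over $P$ by properness. Since $G$ is reductive, $R\Gamma(T)$ is equivariantly quasi-isomorphic to a bounded minimal complex of free modules $P\otimes N^i$, where
$$
N^i=H^i\bigl(R\Gamma(T)\otimes^{\mathbf L}_P\CC\bigr).
$$
Tensoring with the Koszul resolution of $\CC$ shows that $R\Gamma(T)\otimes^{\mathbf L}_P\CC=R\Gamma(T\otimes^{\mathbf L}_P\CC)$. So $N^i$ is filtered by subquotients of the modules $H^q(\Tor_p^P(T,\CC))$ with $q-p=i$. By (a), only $V_j$ with $j<60$ occur in $N^i$. Also $H^0(\Tor^P_{\rho+1}(T,\CC))=0$, so $N^i=0$ for $i<-\rho$.

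Take $G$-invariants and put $C^i=(P\otimes N^i)^G$. By Theorem \ref{th:VdB}, we have $H^j_\fm(C^i)=0$ for $j<19$, where $\fm$ is the irrelevant ideal of $P^G$. As $C^\bullet$ lives in degrees at least $-\rho$, its local hypercohomology vanishes in degrees below $19-\rho$. By (b) and \eqref{eq:Bcoh}, the only cohomology of $C^\bullet$ is $T^B$, in degree $0$. Hence $T^B$ has depth at least $19-\rho$, which is its dimension.
\end{proof}

\begin{theorem}\label{th:CM}
The algebra $M_*(\Orth^+(M_R))$ is Cohen--Macaulay for $R=A_1$, $A_2$, $D_4$, $E_6$, $E_7$ and $E_8$.
\end{theorem}

\begin{proof}
For $R=E_8$ this follows from Theorem \ref{th:18} and \cite{HR74}. In the other cases we verify the conditions of Proposition \ref{prop:criterion} and apply Proposition \ref{prop:model}.

(a) For $S=D_4$, $E_6$, $E_7$, the space $\Tor^P_*(T,\CC)$ is the exterior algebra on the $\rho+1$ variables which are set to zero. Their $B$-weights are positive, with sum $44$, $54$ and $58$ respectively.

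For $S=A_1$, the elements $a_0,\dots,a_8,b_2,\dots,b_{12}$ form a regular sequence on $T'$ with quotient $\CC[u]/(u^2)$. So $\Tor_*^P(T',\CC)$ is the Koszul homology of $b_0,b_1$ on this quotient. Its $B$-weights lie between $0$ and $26$, and those of $\Tor_2$ are $22$ and $26$. For $S=A_2$ we divide further by the non-zero-divisor $h$, of $B$-weight $12$. By the long exact sequence, the $B$-weights lie between $0$ and $38$, and those of $\Tor_3$ are at least $34$.

(b) The functor $N\mapsto N_2/\partial N_0$ is right exact. In a $G$-module every vector of positive weight lies in the image of $\partial$. So the functor vanishes on $P$ and on its quotients, which settles $S=D_4$, $E_6$, $E_7$. For the other two cases it suffices to treat $T'$, and even the cokernel $C$ of $P\to T'$.

The $P$-module $C$ is generated by $u$. In $T'$ we have
$$
a_0u=-\tfrac32b_0,\qquad a_1u=-b_1,\qquad b_0u=\tfrac29a_0^2,\qquad b_1u=\tfrac13a_0a_1 .
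$$
Hence $C$ is a quotient of the $B$-module $uP'$, where $P'=P/(a_0,a_1,b_0,b_1)$. Since $u$ has $B$-weight $4$ and $\partial u=0$, we must show that $\partial\colon P'_{-4}\to P'_{-2}$ is onto.

Division of $a$ and $b$ by $t^2$ identifies $P'$ with the coordinate ring of $V_6\oplus V_{10}$. This makes $P'$ a $G$-module with the same operator $\partial$, in which the weight of each variable exceeds its $B$-weight by $2$. A monomial with $d$ factors and $B$-weight $-2$ thus has weight $2d-2$ for the new action. If $d\geq 2$, this is positive and the monomial lies in the image of $\partial$. The only other monomials of $B$-weight $-2$ are $a_5=\frac13\partial a_6$ and $b_7=\frac15\partial b_8$. This proves (b).
\end{proof}

Theorem \ref{mth1} now follows: (1) implies (2) trivially, (2) implies (3) by Theorem \ref{th:classification}, and (3) implies (1) by Theorem \ref{th:CM}.

We close with a question about the remaining groups of Theorem \ref{th:classification}. For $p=2$, the first two lattices in \eqref{eq:extra} are the period lattices of \cite{Laz09} and \cite{LPZ18}, in agreement with Corollary \ref{cor:Fano}.

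\begin{question}
Is $M_*(\Orth^+(M))$ Cohen--Macaulay for all six lattices $M$ in \eqref{eq:extra}?
\end{question}

\end{document}
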